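# An elementary proof that embedding calculus converges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Goodwillie–Weiss convergence theorem for spaces of smooth embeddings, with the full connectivity estimate, in every handle codimension at least three. The Goodwillie–Klein multiple disjunction theorem is not assumed. We prove the case that is needed by one dimension count and one deformation, which slows down an isotopy by different amounts at different points. No surgery, concordance theory, Poincaré embeddings or Blakers–Massey theorem is used.

## 1. Introduction

Let $M^m$ and $N^n$ be smooth manifolds without boundary, with $m\le n$. For open $W\subset M$ put $F(W)=\operatorname{emb}(W,N)$. Weiss's Taylor approximation $T_kF(W)$ is the homotopy limit of $F(U)$ over the open sets $U\subset W$ diffeomorphic to a disjoint union of at most $k$ open balls [W]. Restriction gives a map $\eta_k:F(W)\to T_kF(W)$.

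**Theorem A** (Goodwillie–Weiss [GW, Corollary 2.5]). *Suppose that $W$ has a proper Morse function $W\to[0,\infty)$ whose critical points have index at most $q$, where $q<n-2$. Then for $k\ge1$ the map $\eta_k:F(W)\to T_kF(W)$ is*
$$\big(k(n-2-q)-q+1\big)\text{-connected}.$$
*Consequently $F(W)\simeq\operatorname{holim}_kT_kF(W)$. In particular, this equivalence holds for every $W$ if $m<n-2$, and for every $W$ without compact components if $m=n-2$.*

The difficulty lies in the following disjunction theorem. Here $N$ may have boundary. Let $P=D^p$, and fix an embedding $\partial P\to\partial N$. Let $E$ be the space of neat embeddings $P\to N$ extending it. Let $Q_1,\dots,Q_r$, with $r\ge1$, be pairwise disjoint compact neat submanifolds of $N$ that miss the image of $\partial P$. For $S\subset\{1,\dots,r\}$, let $E_S\subset E$ consist of the embeddings that miss $Q_i$ for all $i\in S$.

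**Theorem B** (Goodwillie–Klein [GK2]). *If $n-p\ge3$ and each $Q_i$ has codimension $d_i\ge2$, then the cube $S\mapsto E_S$ is $c$-cartesian, where*
$$c=1-p+\sum_{i=1}^r(d_i-2).$$

A cube is *$c$-cartesian* if the map from its initial vertex to the homotopy limit of the remaining vertices is $c$-connected.

### Previous proofs

Goodwillie and Weiss quote multiple disjunction and deduce Theorem A from it. The proof of multiple disjunction in [GK2] starts from a disjunction theorem for Poincaré embeddings [GK1]. It passes through finite and simple Poincaré complexes, reaches block embeddings by surgery, and reaches smooth embeddings by Goodwillie's memoir on concordance embeddings [G1]. Further arguments recover a lost degree of connectivity and treat low dimensions. This is the only route to the full theorem that I know of in the literature.

General position and the higher Blakers–Massey theorem give a weaker disjunction estimate [GK1, appendix]. This yields convergence when $n>2m+2$. Šarčević and Volić [ŠV] give a streamlined account in that range for $N=\mathbb R^n$.

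### What is new

The statements are known. The new contribution is the direct proof of Theorem B in §§2–4, which replaces the use of [G1], [GK1] and [GK2]. It gives the exact constant at once, and it needs no separate treatment of low dimensions or of $\pi_0$. Section 5 deduces Theorem A by a handle induction. No result of those three works or of [GW] is assumed.

The idea is easiest to see for $r=2$. Let $e_t:P\to N$ be an isotopy such that $e_0$ misses $Q_2$ and $e_1$ misses $Q_1$. We look for an embedding missing both, of the form $x\mapsto e_{\lambda(x)}(x)$. This map is injective provided $\lambda(x)=\lambda(x')$ whenever the tracks of $x$ and $x'$ cross. Each further crossing in a chain of tracks costs $n-p-2\ge1$ dimensions, so generic chains have bounded length. If $c\ge0$, no chain joins $Q_1$ to $Q_2$. Urysohn's lemma then supplies $\lambda$, equal to $1$ on tracks meeting $Q_1$ and to $0$ on tracks meeting $Q_2$. For general $r$ we repeat this move $r-1$ times.

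Several ingredients have precedents. Reparametrizing a cube coordinate by a cut-off function occurs in Puppe's proof of homotopy excision; see [M] for that method and its cubical version. Counting iterated intersections in codimension three is familiar from engulfing [S] and sunny collapsing [H, G1]. The helix in Lemma 4 is the usual corrugation device. The reductions and the handle splitting in §5 follow the pattern of [BLR], [GW, §§1, 3] and [GK2, §1].

### Standard facts used

We use basic differential topology: transversality, collars, tubular neighbourhoods, isotopy extension and handle decompositions. We also use three formal rules for maps of cubes $\mathcal X\to\mathcal Y\to\mathcal Z$, each map being regarded as a cube of one higher dimension [G2, 1.6, 1.8, 1.18].

* **(C1)** If $\mathcal Y$ and $\mathcal X\to\mathcal Y$ are $c$-cartesian, so is $\mathcal X$. If $\mathcal X$ is $c$-cartesian and $\mathcal Y$ is $(c+1)$-cartesian, then $\mathcal X\to\mathcal Y$ is $c$-cartesian.
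* **(C2)** A composite of $c$-cartesian maps is $c$-cartesian. If $\mathcal X\to\mathcal Z$ is $c$-cartesian and $\mathcal Y\to\mathcal Z$ is $(c+1)$-cartesian, then $\mathcal X\to\mathcal Y$ is $c$-cartesian.
* **(C3)** The map $\mathcal X\to\mathcal Y$ is $c$-cartesian if and only if the cube of homotopy fibres over each point of the initial vertex of $\mathcal Y$ is $c$-cartesian.

Finally, we use the basic properties of the Taylor approximations [W, 1.4, 3.8, 4.1], which hold in every codimension.

* **(T1)** The functors $F$ and $T_kF$ take isotopy equivalences to equivalences, and unions of increasing sequences to homotopy limits.
* **(T2)** If $A_0,\dots,A_k$ are disjoint closed subsets of $W$, the cube $S\mapsto T_kF(W\setminus\bigcup_{i\in S}A_i)$ is cartesian.
* **(T3)** The map $\eta_k$ is an equivalence on a disjoint union of at most $k$ balls. This is immediate from the definition.

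## 2. Theorem B as a deformation problem

Write $I=[0,1]$. For a space $X$ with subspaces $X_1,\dots,X_r$, let $\mathcal H(X;X_1,\dots,X_r)$ be the space of maps $h:I^{r-1}\to X$ such that
$$t_i=1\ \Rightarrow\ h(t)\in X_i,\qquad t_i=0\ \Rightarrow\ h(t)\in X_{i+1}\cap\dots\cap X_r .$$
For $r=1$ this is $X$. For $r>1$, reading $t_1$ as a path parameter exhibits it as the homotopy pullback of
$$\operatorname{Map}(I^{r-2},X_2\cap\dots\cap X_r)\to\mathcal H(X;X_2,\dots,X_r)\leftarrow\mathcal H(X_1;X_1\cap X_2,\dots,X_1\cap X_r).$$
The left term is equivalent to $X_2\cap\dots\cap X_r$, so this is the usual recursion for the homotopy limit of a punctured cube. Thus $\mathcal H$ is the homotopy limit of the punctured cube of intersections. The canonical map from $X_1\cap\dots\cap X_r$ is the inclusion of the constant maps.

Take $\mathcal H=\mathcal H(E;E_1,\dots,E_r)$, and let $\mathcal H'$ be the subspace of maps with image in $E_r$. Then $\mathcal H'$ is the same construction for the cube $S\mapsto E_{S\cup\{r\}}$. That cube is cartesian, because its maps in direction $r$ are identities. So $E_{\{1,\dots,r\}}\simeq\mathcal H'$, and Theorem B says that the pair $(\mathcal H,\mathcal H')$ is $c$-connected.

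Fix $0\le j\le c$ and put $B=I^{r-1}\times D^j$. Write points of $B\times P$ as $a=(t,z,x)$. A *family* is a smooth map $e:B\times P\to N$ such that $e(b,-)\in E$ for all $b\in B$. It is *admissible* if $e(t,z,x)\notin Q_l$ in each of the following cases:

* $l<r$ and $t_l=1$;
* $t_i=0$ for some $i<l$;
* $l=r$ and $z\in\partial D^j$.

Admissibility is a $C^0$-open condition on families. After smoothing, a map $(D^j,\partial D^j)\to(\mathcal H,\mathcal H')$ is exactly an admissible family. It therefore suffices to prove the following.

> **Goal.** Every admissible family is homotopic, through admissible families, to one that misses $Q_r$.

## 3. The dimension count

Let $e$ be a family and $A\subset B\times P$ a finite set. Define:

* $\xi$, the number of distinct $x$-coordinates in $A$;
* $\tau$, the number of distinct pairs $(i,t_i(a))$ with $a\in A$ and $t_i(a)\ne0$;
* $\delta=|A|-|e(A)|$;
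* $\mu_i=|e(A)\cap Q_i|$.

Call $e$ *generic* if every finite $A\subset B\times\operatorname{int}P$ on which $z$ is constant satisfies
$$n\delta+\sum_i d_i\mu_i\le j+\tau+p\xi. \tag{1}$$

**Lemma 1.** *Generic families are $C^\infty$-dense among all families.*

*Proof.* This is multijet transversality for $0$-jets. Enumerate a nonempty $A$ as a tuple of $\alpha$ distinct points. Its *pattern* records which $t_i$-coordinates vanish or agree, which $x$-coordinates agree, which images agree, and which images lie in which $Q_i$. There are countably many patterns.

The source conditions of a pattern define a set $\Lambda$ of tuples of distinct points, lying in a linear space of dimension $j+\tau+p\xi$. The target conditions define a closed submanifold $Z\subset(\operatorname{int}N)^\alpha$ of codimension $n\delta+\sum d_i\mu_i$.

Suppose the pattern violates (1). The images of distinct points of $B\times\operatorname{int}P$ can be perturbed independently. So by Sard's theorem, the families for which $e^{\times\alpha}$ maps a given compact subset of $\Lambda$ off $Z$ form an open dense set. Exhaust each $\Lambda$ by compact sets and apply Baire's theorem. ∎

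We may thus assume that the admissible family $e$ in the Goal is generic. If $r=1$, a point mapping to $Q_1$ would give $d_1\le j+p$ by (1), contrary to $j\le c$. So assume from now on that $r\ge2$.

An *$e$-chain* is a finite sequence in $B\times P$ in which consecutive points have the same $x$-coordinate or the same image under $e$. A set is *$e$-connected* if any two of its points are joined by an $e$-chain within the set.

An *$s$-slice* is a subset of $B\times P$ obtained by fixing $z$ and $t_{s+1},\dots,t_{r-1}$. An *$i$-witness* for $a$ is a point of $e^{-1}(Q_i)$ in the $i$-slice of $a$. A set $A$ *has witnesses up to level $h$* if it contains an $i$-witness for $a$ whenever $a\in A$, $1\le i\le h$ and $t_i(a)\neq0$.

Note that an $e$-chain containing a point with $x\in\partial P$ has constant $x$, and its image misses every $Q_i$.

**Lemma 2.** *Let $e$ be any generic family, and let $1\le s\le r-1$. If $A$ is a nonempty finite $e$-connected subset of an $s$-slice and has witnesses up to level $s-1$, then*
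$$(\xi-1)+\sum_i(d_i-2)\mu_i+\mu_{r-1}+\mu_r\le j+p+(r-1-s). \tag{2}$$

*Proof.* If $\xi=1$ and all $\mu_i$ vanish, there is nothing to prove. Otherwise $A\subset B\times\operatorname{int}P$.

Suppose that $e(a)$ lies in no $Q_i$ and is the image of no other point of $A$. Then $a$ is not the only point of $A$, and its neighbours in any chain have the same $x$-coordinate as $a$. Deleting $a$ therefore preserves the hypotheses and the numbers $\xi,\mu_i$. So we may assume that every point of $e(A)$ outside $\bigcup Q_i$ has at least two preimages in $A$.

Form the bipartite graph whose vertices are the $x$-coordinates and the images of the points of $A$, with one edge for each point of $A$. It is connected, so $\xi+|e(A)|\le|A|+1$. That is,
$$\xi-1\le\delta. \tag{3}$$

To bound $\tau$, let each $a\in A$ *mark* the pair $(i,t_i(a))$ given by its first nonzero $t$-coordinate. If $e(a)\in Q_h$, let it also mark the pair given by its first nonzero $t$-coordinate of index greater than $h$. A mark is omitted if the coordinate does not exist. In particular there is no second mark when $h\ge r-1$.

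Every pair $(i,t_i(a))$ with $i\le s$ and $t_i(a)\ne0$ is marked. Indeed, either it comes from the first nonzero coordinate of $a$, or there is a largest $h<i$ with $t_h(a)\ne0$. In the second case an $h$-witness for $a$ marks it. There are at most $r-1-s$ pairs with $i>s$.

Suppose $y\in e(A)$ has $w$ preimages in $A$. The number of marks they make is at most
$$\begin{cases} w\le 2(w-1) & \text{if } y\notin\bigcup Q_i,\\ 2w=2(w-1)+2 & \text{if } y\in Q_1\cup\dots\cup Q_{r-2},\\ w\le 2(w-1)+1&\text{if } y\in Q_{r-1}\cup Q_r.\end{cases}$$
Summing over $y$ gives
$$\tau\le2\delta+2\sum_i\mu_i-\mu_{r-1}-\mu_r+(r-1-s).$$
Substituting this and (3) into (1), we obtain
$$(n-p-2)\delta+\sum_i(d_i-2)\mu_i+\mu_{r-1}+\mu_r\le j+p+(r-1-s).$$
Since $n-p-2\ge1$, inequality (3) now gives (2). ∎

Put $\ell=j+p+r$. Inequality (2) implies $\xi\le\ell$. In an $e$-connected set with at most $\ell$ values of $x$, any two points are joined by a chain of at most $2\ell$ points, because a shortest chain uses each value of $x$ at most twice.

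We now describe the part of $e$ that will survive the first $s$ deformations. Put $L_0=B\times P$. For $1\le s\le r-1$, let $C_s$ be the set of points that are joined to $e^{-1}(Q_s)$ by an $e$-chain lying in $L_{s-1}$ and in a single $s$-slice. Put
$$L_s=C_s\cup\{a\in L_{s-1}:t_s(a)=0\}\subset L_{s-1}.$$

**Lemma 3.** *The sets $C_s$ and $L_s$ are compact, $C_s\subset B\times\operatorname{int}P$, and $e(L_{r-1})$ misses $Q_r$.*

*Proof.* First we show that any finite $e$-connected $A\subset L_h$ can be enlarged to a finite $e$-connected set with witnesses up to level $h$, without meeting any new $h$-slices.

Take $i=h,h-1,\dots,1$ in turn. At the start of stage $i$ the set lies in $L_i$, so each of its points $a$ with $t_i(a)\ne0$ lies in $C_i$. For each such $a$, adjoin a chain from $a$ to $e^{-1}(Q_i)$ that lies in $L_{i-1}$ and in the $i$-slice of $a$. The end of this chain is an $i$-witness for all its points. At levels above $i$, the new points have the same coordinates as $a$, so the witnesses for $a$ serve for them too. The enlarged set lies in $L_{i-1}$, and the process continues.

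Apply this with $h=s-1$. By Lemma 2, every finite $e$-connected subset of $L_{s-1}$ in an $s$-slice has at most $\ell$ values of $x$. Hence chains of $2\ell$ points, with repetition allowed, suffice in the definition of $C_s$. If $L_{s-1}$ is compact, these chains form a compact space. So $C_s$ and $L_s$ are compact by induction. The remark before Lemma 2 gives $C_s\subset B\times\operatorname{int}P$.

Finally, suppose $a\in L_{r-1}$ and $e(a)\in Q_r$. By admissibility, every $t_i(a)$ is nonzero. Enlarge $\{a\}$ as above with $h=r-1$. The resulting set has $\mu_i\ge1$ for all $i$. Then (2) with $s=r-1$ gives $\sum(d_i-2)+2\le j+p$. This says $j\ge c+1$, a contradiction. ∎

## 4. The deformation

Fix $1\le s\le r-1$ and a family $f$. Within each subset of $B\times P$ on which only $t_s$ and $x$ vary, call the maximal $f$-connected subsets *$f$-classes*.

Suppose $f$ is generic. Renumber the $t$-coordinates so that $t_s$ comes first; this does not affect genericity. Lemma 2 for $1$-slices requires no witnesses, and it shows that each class has at most $\ell$ values of $x$. So points in the same class are joined by chains of $2\ell$ points, and lying in the same class is a closed equivalence relation. It follows that the space of classes is compact Hausdorff, and that the union of the classes meeting a compact set is compact.

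Let $K\subset\operatorname{int}P$ be compact. Call $f$ *prepared* if it is generic and the map $(t_s,x)\mapsto f(t,z,x)$ is an immersion at every point with $x\in K$.

For a function $\lambda:B\times P\to I$ and $u\in I$, let $\Phi_u:B\times P\to B\times P$ be the map that multiplies the coordinate $t_s(a)$ by $1-u+u\lambda(a)$ and fixes the other coordinates. Then $\Phi_0$ is the identity, and $\Phi_u(a)$ lies in the class of $a$.

**Lemma 4.**

(a) *Every family can be made prepared by an arbitrarily $C^0$-small homotopy through families.*

(b) *Let $f$ be prepared. Let $A_0,A_1$ be disjoint compact unions of $f$-classes, where $A_0$ contains all points with $x\notin K$. Then there is a smooth $\lambda$, equal to $0$ on $A_0$ and to $1$ on $A_1$, such that $f\circ\Phi_u$ is a family for every $u\in I$.*

*Proof.* (a) Since $B\times P$ is contractible and $n-p\ge2$, the embeddings $f(b,-)$ have two independent normal fields $\nu_1,\nu_2$ depending smoothly on $b$. Choose a smooth $\beta:P\to I$, supported in $\operatorname{int}P$ and equal to $1$ near $K$. For small $v\in\mathbb R^2$ put
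$$\Psi(b,x,v)=\exp_{f(b,x)}\big(\beta(x)(v_1\nu_1+v_2\nu_2)\big).$$
For $\varepsilon$ small and $|v|\le\varepsilon$, each $\Psi(b,-,v)$ lies in $E$, and $\Psi(b,-,-)$ is an immersion where $x\in K$.

Substituting $v=u\varepsilon(\cos\omega t_s,\sin\omega t_s)$, for $u\in I$, gives a homotopy of families. Its $C^0$-size is $O(\varepsilon)$, independently of $\omega$. Fix $\varepsilon$. At $u=1$, the $t_s$-derivative divided by $\varepsilon\omega$ is
$$\partial_v\Psi\cdot(-\sin\omega t_s,\cos\omega t_s)+O(1/\omega).$$
For large $\omega$ this is independent of the $x$-derivatives throughout $B\times K$. Now apply Lemma 1; a small perturbation preserves the immersion condition.

(b) Let $R$ be the set of pairs $(a,a')$ of distinct points that differ only in $(t_s,x)$ and satisfy $f(a)=f(a')$ and $x(a)\in K$. Immersions are locally injective, locally uniformly in parameters. So $R$ has no limit points on the diagonal, and is compact. The condition
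$$\big(\Phi_u(b,x),\Phi_u(b,x')\big)\notin R\quad\text{for all }u,b,x,x' \tag{4}$$
is therefore $C^0$-open in $\lambda$.

Condition (4) holds if $\lambda$ is constant on classes. For if the displayed pair lay in $R$, then $(b,x)$ and $(b,x')$ would lie in one class. The two points of the pair would then have the same parameter in $B$, contradicting the injectivity of that member of $f$.

Urysohn's lemma on the space of classes gives a continuous $\lambda$ that is constant on classes, equal to $0$ near $A_0$, and equal to $1$ near $A_1$. Approximate it by a smooth function into $I$ that has the same values on $A_0\cup A_1$ and still satisfies (4).

Consider the map $x\mapsto f\Phi_u(b,x)$. Outside $K$ we have $\lambda=0$, so there it agrees with a single member of $f$. Together with (4), this shows that it is injective. At a point of $K$ it is the composite of a graph $x\mapsto(t_s(x),x)$ and an immersion, so it is an immersion. It also takes $\operatorname{int}P$ into $\operatorname{int}N$. Hence it lies in $E$. ∎

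Let $\pi_s(t,z,x)=(t_{s+1},\dots,t_{r-1},z,x)$, and define the compact set
$$G_s=\{(\pi_sa,e(a)):a\in L_s\}\subset I^{r-1-s}\times D^j\times P\times N.$$

**Lemma 5.** *Let $0\le s\le r-1$, and let $O$ be an open neighbourhood of $G_s$. Then $e$ is admissibly homotopic to a family $g$ such that $(\pi_sa,g(a))\in O$ for all $a\in B\times P$.*

*Proof.* For $s=0$ take $g=e$. Let $s\ge1$. By Lemma 3, we can choose a compact $K\subset\operatorname{int}P$ with $C_s\subset B\times\operatorname{int}K$.

By induction and Lemma 4(a), there are prepared families $f_1,f_2,\dots$, admissibly homotopic to $e$, such that the image of $(\pi_{s-1},f_i)$ lies within distance $1/i$ of $G_{s-1}$. Since $L_{s-1}$ is compact, every sequence $a_i$ in $B\times P$ has a subsequence along which
$$(\pi_{s-1}a_i,f_i(a_i))\longrightarrow(\pi_{s-1}\bar a,e(\bar a))\quad\text{for some }\bar a\in L_{s-1}. \tag{5}$$

We claim that for large $i$ the family $f=f_i$ has two properties.

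1. If $t_s(a)=0$, then $(\pi_sa,f(a))\in O$.
2. If the $f$-class of $a$ meets $f^{-1}(Q_s)$, then $(\pi_sa,f(a))\in O$ and $x(a)\in\operatorname{int}K$.

Suppose that property 1 fails at points $a_i$ for infinitely many $i$, and apply (5). The map $\pi_{s-1}$ records $t_s$, so $t_s(\bar a)=0$ and $\bar a\in L_s$. Then $(\pi_sa_i,f_i(a_i))$ converges to a point of $G_s\subset O$, a contradiction.

Suppose that property 2 fails at points $a_i$ for infinitely many $i$. Join $a_i$ to $f_i^{-1}(Q_s)$ by an $f_i$-chain of $2\ell$ points in its class. Pass to a subsequence in which each link has a fixed type, either equal $x$ or equal image. Apply (5) at each of the $2\ell$ positions. The resulting points form an $e$-chain from $\bar a$ to $e^{-1}(Q_s)$, lying in $L_{s-1}$ and in one $s$-slice. Thus $\bar a\in C_s$, so $(\pi_s\bar a,e(\bar a))\in O$ and $x(\bar a)\in\operatorname{int}K$. These are open conditions, so we again have a contradiction. This proves the claim.

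Fix such an $f$. Let $A_1$ be the union of the classes meeting $f^{-1}(Q_s)$. Let $A_0$ be the union of the classes containing a point $a$ with $(\pi_sa,f(a))\notin O$ or $x(a)\notin\operatorname{int}K$. These sets are compact, and they are disjoint by property 2. Lemma 4(b) gives a homotopy of families $f\Phi_u$.

This homotopy is admissible. The map $\Phi_u$ changes only $t_s$, and it preserves the face $t_s=0$. So we need only check that $Q_s$ is missed when $t_s=1$. If $f\Phi_u(a)\in Q_s$, then $a\in A_1$, so $\Phi_u(a)=a$. Since $f$ is admissible, $t_s(a)\ne1$.

Put $g=f\Phi_1$. For any $a$, the point $a'=\Phi_1(a)$ satisfies $(\pi_sa,g(a))=(\pi_sa',f(a'))$. If $a\notin A_0$, this lies in $O$ because $a'\notin A_0$. If $a\in A_0$, then $t_s(a')=0$, and it lies in $O$ by property 1. ∎

**Proof of Theorem B.** By Lemma 3, the set $O=D^j\times P\times(N\setminus Q_r)$ is an open neighbourhood of $G_{r-1}$. Lemma 5 gives an admissible homotopy from $e$ to a family that misses $Q_r$. This is the Goal. ∎

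## 5. Proof of Theorem A

Return to $M$ and $N$ without boundary. We evaluate $F$ and $T_kF$ on a compact codimension-zero submanifold of $M$ by taking its interior. By (T1), we may round corners and add collars freely. For disjoint handles $H_i$, write $H_S=\bigcup_{i\in S}H_i$.

**Lemma 6.** *Let $H_0,\dots,H_r\subset M$, with $r\ge1$, be disjoint handles of indices $p_i\le n-3$ attached to a compact codimension-zero submanifold $V$. Then the cube $S\mapsto F(V\cup H_S)$ is $c$-cartesian, where*
$$c=3-n+\sum_{i=0}^r(n-p_i-2)=1-p_0+\sum_{i=1}^r(n-p_i-2).$$

*Proof.* Up to equivalence we may use embeddings of the compact manifolds themselves. The restriction maps are then fibrations, by isotopy extension. Fix an embedding $g$ of $V\cup H_1\cup\dots\cup H_r$. By (C3), it suffices to treat the $r$-cube whose vertex at $S\subset\{1,\dots,r\}$ is the space of extensions of $g|_{V\cup H_S}$ over $H_0$. We reduce this cube to that of Theorem B in three steps, each natural in $S$.

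*Remove $V$.* Choose a thin normal disc bundle $T$ of $g(V)$ that meets each $g(H_i)$ only in its attaching region. Round its corners and put $N'=N\setminus\operatorname{int}T$. A compact family of extensions over $H_0$ misses a sufficiently thin disc bundle, except along the attaching region. A radial expansion fixing the image of $g$ then moves the family into $N'$. By uniqueness of collars, our vertex is thus equivalent to the space of embeddings $H_0\to N'\setminus g(H_S)$ that equal $g$ on the attaching region and meet $\partial N'$ exactly there, transversally.

*Replace $H_0$ by its core $P=D^{p_0}$.* Restriction to $P$ is a fibration. By uniqueness of tubular neighbourhoods, its fibre is equivalent to the space of normal $(m-p_0)$-frame fields along the embedded core that extend the given one on $\partial P$. This does not depend on $S$, so the cubes of fibres are cartesian. By (C3) and (C1), it suffices to treat the cube of embeddings $P\to N'\setminus g(H_S)$.

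*Replace $g(H_i)$ by its core $Q_i$, for $i\ge1$.* There are ambient isotopies of $N'$, fixed near $\partial P$, that shrink each $g(H_i)$ within itself into an arbitrarily small neighbourhood of $Q_i$. Their inverses deform any compact family missing the $Q_i$, for $i\in S$, to one missing $g(H_S)$. Embeddings that already miss $g(H_S)$ continue to do so. Hence this replacement is a weak equivalence at every vertex.

Now apply Theorem B with $p=p_0$ and $d_i=n-p_i$. ∎

Fix $k\ge1$ and $q\le n-3$, and put
$$\kappa=k(n-2-q)-q+1=3-n+(k+1)(n-q-2).$$
For disjoint handles $H_1,\dots,H_b$ attached to $V$, with $b\ge0$, let $\mathcal E(V;H_1,\dots,H_b)$ denote the $(b+1)$-cube
$$\eta_k:F(V\cup H_\bullet)\to T_kF(V\cup H_\bullet).$$

**Lemma 7.** *Suppose $V$ is built from finitely many handles of index at most $q$, and $H_i$ has index $p_i\le q$. Then $\mathcal E(V;H_1,\dots,H_b)$ is $\gamma$-cartesian, where $\gamma=\kappa+\sum_i(q-p_i)$.*

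*Proof.* Suppose $b\ge k+1$. The $T_kF$-cube is cartesian by (T2) and (C1). The $F$-cube is $\gamma$-cartesian by Lemma 6, since
$$3-n+b(n-q-2)+\sum_i(q-p_i)\ge\gamma .$$
So the assertion follows from (C1).

For $b\le k$ we use downward induction on $b$ and, for fixed $b$, upward induction on $\sum p_i$.

*Case 1: every $p_i$ is zero.* This includes $b=0$. Induct on the number of handles of $V$. If $V=\emptyset$, the cube is cartesian by (T3). Otherwise write $V=V'\cup H$, where $H$ is the last handle. The map
$$\mathcal E(V;H_1,\dots,H_b)\to\mathcal E(V';H_1,\dots,H_b)$$
is the cube $\mathcal E(V';H,H_1,\dots,H_b)$. Both this map and its target are $\gamma$-cartesian by induction. By (C1), so is its source.

*Case 2: some index, say $p_1$, is positive.* Cut the core of $H_1$ by two parallel hyperplanes. This writes $H_1=H_-\cup H'\cup H_+$. The middle piece $H'$ is a $(p_1-1)$-handle on $V$, and $H_\pm$ are disjoint $p_1$-handles on $V\cup H'$. Each of $H_\pm$ cancels $H'$.

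Write $\mathcal Y(U)=\mathcal E(U;H_2,\dots,H_b)$ and consider the square of cubes
$$\begin{array}{ccc}
\mathcal Y(V\cup H_1)&\longrightarrow&\mathcal Y(V\cup H'\cup H_+)\\
\downarrow&&\downarrow\\
\mathcal Y(V\cup H'\cup H_-)&\longrightarrow&\mathcal Y(V\cup H').
\end{array}$$
By cancellation and (T1), the upper right and lower left corners map to $\mathcal Y(V)$ by equivalences. The map $\mathcal Y(V\cup H')\to\mathcal Y(V)$ is $(\gamma+1)$-cartesian by induction on $\sum p_i$. So the right vertical map is $\gamma$-cartesian by (C2).

The whole square is $\mathcal E(V\cup H';H_-,H_+,H_2,\dots,H_b)$, which is $\gamma$-cartesian by induction on $b$. By (C1), the left vertical map is $\gamma$-cartesian. That map is equivalent to $\mathcal E(V;H_1,\dots,H_b)$. ∎

**Proof of Theorem A.** Choose regular sublevel sets $\emptyset=V_0\subset V_1\subset\cdots$ of the Morse function whose interiors exhaust $W$. Up to isotopy equivalence, each $V_{i+1}$ is obtained from $V_i$ by attaching finitely many handles of index at most $q$.

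Fix a point of $T_kF(W)$, and let $R_i$ be the homotopy fibre of $F(V_i)\to T_kF(V_i)$ over its restriction. The space $R_0$ is contractible. Lemma 7 with $b=1$, together with (C2) and (C3), shows that each map $R_{i+1}\to R_i$ is $\kappa$-connected. By (T1), the homotopy fibre of $\eta_k$ on $W$ is $\operatorname{holim}_iR_i$.

Replace this tower by a tower of fibrations. Each of these has the right lifting property for $\partial D^j\subset D^j$ when $0\le j\le\kappa$. By successive lifting, so does $\lim_iR_i\to R_0$. Hence $\operatorname{holim}_iR_i$ is $(\kappa-1)$-connected, and $\eta_k$ is $\kappa$-connected.

Since $n-2-q>0$, the connectivity tends to infinity with $k$. Therefore $F(W)\to\operatorname{holim}_kT_kF(W)$ is a weak equivalence, and so a homotopy equivalence of the fibrant simplicial sets used in [GW].

Finally, every $W$ has a proper Morse function $W\to[0,\infty)$, whose indices are at most $m$. If $W$ has no compact component, the function can be chosen with no critical point of index $m$. Taking $q=m$ and $q=m-1$, respectively, gives the last two assertions. ∎

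## References

[BLR] D. Burghelea, R. Lashof and M. Rothenberg, *Groups of automorphisms of manifolds*, Lecture Notes in Math. 473, Springer, 1975.

[G1] T. G. Goodwillie, *A multiple disjunction lemma for smooth concordance embeddings*, Mem. Amer. Math. Soc. 86 (1990), no. 431.

[G2] T. G. Goodwillie, *Calculus II: Analytic functors*, K-Theory 5 (1992), 295–332.

[GK1] T. G. Goodwillie and J. R. Klein, *Multiple disjunction for spaces of Poincaré embeddings*, J. Topol. 1 (2008), 761–803.

[GK2] T. G. Goodwillie and J. R. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015), 651–674.

[GW] T. G. Goodwillie and M. Weiss, *Embeddings from the point of view of immersion theory: Part II*, Geom. Topol. 3 (1999), 103–118.

[H] J. F. P. Hudson, *Concordance, isotopy, and diffeotopy*, Ann. of Math. 91 (1970), 425–448.

[M] B. A. Munson, *A purely homotopy-theoretic proof of the Blakers–Massey theorem for $n$-cubes*, arXiv:1205.6668.

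[S] J. Stallings, *The piecewise-linear structure of Euclidean space*, Proc. Cambridge Philos. Soc. 58 (1962), 481–488.

[ŠV] F. Šarčević and I. Volić, *A streamlined proof of the convergence of the Taylor tower for embeddings in $\mathbb R^n$*, arXiv:1707.09201.

[W] M. Weiss, *Embeddings from the point of view of immersion theory: Part I*, Geom. Topol. 3 (1999), 67–101.
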